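# Absolutely Continuous Spectrum of Percolation Hamiltonians

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the adjacency operator on the infinite cluster of independent site percolation on $\mathbb Z^d$, $d\ge3$. We prove that it has absolutely continuous spectrum almost surely if the concentration $p$ of active sites is close to one. As $p\to1$, this spectrum fills the two intervals $2d-2<|E|<2d$ up to a set of vanishing measure. At high concentration this confirms a prediction made by de Gennes, Lafore and Millot in 1959.

## 1. Introduction: Extended states in the quantum percolation model

The quantum percolation model (QPM) is the adjacency operator of the sub-graph of $\mathbb Z^d$ spanned by the active sites of a percolation process. De Gennes, Lafore and Millot [dGLM59] predicted that its spectrum acquires a continuous part in the percolating regime. The study [SAH82] suggested that this happens for $d\ge3$, above a second threshold for $p$. In this paper we prove that for every $d\ge3$, and all $p$ close to one, the QPM has absolutely continuous spectrum.

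Earlier work on $\mathbb Z^d$ concerns other spectral properties. Finitely supported eigenfunctions on the infinite cluster were found in [KE72, CCF+86]. Veselić [Ves05] proved that their energies are dense in the spectrum and are exactly the jumps of the integrated density of states. He pointed out that the existence of continuous spectrum was unproved. Bordenave, Sen and Virág [BSV17] showed that the density of states of supercritical bond percolation on $\mathbb Z^2$ has a non-atomic part. This concerns an averaged measure, and they name delocalisation as the main open problem. On regular trees, absolutely continuous spectrum is present for $p$ near one [Bor15] and absent just above the percolation threshold [BO26].

Our proof keeps the status of a sparse set of sites hidden. On each of these sites, which we call *ports*, we put an absorbing potential chosen by the coherent potential condition [Sov67]. The Green function between the ports defines a unitary matrix $S$, and the numbers $|S_{xy}|^2$ are the conductances of an electrical network. When a port receives its true status, the network changes by the elimination of one vertex, plus a nearly centred fluctuation. For $d\ge3$ the fluctuations are summable. So the ports can be thinned out indefinitely while waves keep travelling between the remaining ones. This is incompatible with purely singular spectrum.

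The closest work is the preprint [OAI26] on the weakly disordered Anderson model with uniformly distributed potential in $d\ge3$. Our induction has the same architecture, and the following ideas appear there:

- artificial damping is gradually replaced by true randomness;
- one controls the fourth powers of the resolvent entries (see also [BDH25]), their squares, and the Dirichlet form given by Ward's identity;
- failed steps are bridged by substitute values, which are later corrected using regularised projection weights;
- surviving failures are counted by trees.

We use no result of [OAI26], and its argument does not cover the QPM. It expands each potential value in infinitely many binary digits, keeps weak damping on at least half of the sites, and ends with spectral averaging. In the QPM a site carries a single bit, a closed site is an infinitely high potential, and spectral averaging is not available. The new elements here are ports of fixed strength and vanishing density, an initial state built from a dilute gas of hard scatterers, and a passage to the spectrum which needs no regularity of the distribution. Our martingale for elimination in random order is modelled on [KS16], and the last step is a semicontinuity argument in the spirit of [BP00].

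The next section states the results. Section 3 introduces ports. Sections 4 and 5 thin them out, and Section 6 corrects the substitute values. Section 7 constructs the initial state. Section 8 iterates the construction and proves the theorem.

## 2. Results

Let the sites of $\mathbb Z^d$ be independently *open* (active) with probability $p$, and *closed* otherwise. Let $X(\omega)$ be the set of open sites and $X^\infty(\omega)$ the union of its infinite components. Denote by $H_\omega$ the adjacency operator on $\ell^2(X(\omega))$, and by $H^\infty_\omega$ and $H^\Lambda_\omega$ its restrictions to $X^\infty(\omega)$ and $X(\omega)\cap\Lambda$.

Let $G_\omega(x,y;z)$ be the kernel of $(H_\omega-z)^{-1}$. Then $\pi^{-1}\operatorname{Im}G_\omega(x,x;E+i0)$ is the density of the absolutely continuous part of the spectral measure of $\delta_x$. By [Ves05, Theorem 2.1], the absolutely continuous spectrum of $H_\omega^\infty$ is almost surely a non-random set $\Sigma^\infty_{ac}$. Put
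$$J=\{E\in\mathbb R\mid 2d-2<|E|<2d\}.$$

**Theorem 2.1.** *Let $d\ge3$ and $\epsilon>0$. There is $p_0<1$ such that for every $p\in\,]p_0,1[$ there is a Borel set $\mathcal E\subset J$, with $|J\setminus\mathcal E|<\epsilon$, having the following property. Almost surely, for Lebesgue almost every $E\in\mathcal E$,*
$$\operatorname{Im}G_\omega(x,x;E+i0)>0\quad\text{for some }x\in X^\infty(\omega).$$
*In particular $|J\setminus\Sigma_{ac}^\infty|<\epsilon$.*

The density of states of $H^\infty_\omega$ is the expected spectral measure of $\delta_0$ on the event $0\in X^\infty(\omega)$. Hence we obtain

**Corollary 2.2.** *For these $p$, the absolutely continuous part of the density of states of $H^\infty_\omega$ has a positive density almost everywhere on $\mathcal E$.*

*Remark.* By [Ves05] the eigenvalues of $H_\omega^\infty$ are dense in the spectrum, so there is no interval of purely absolutely continuous spectrum. We make no claim about $d=2$, about bond percolation, or about the size of $p_0$.

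## 3. Ports and their scattering matrix

### Conventions

Put $\lambda=1-p$. Since the lattice is bipartite, it suffices to treat positive energies. We fix $E$ in a compact set $I\subset\,]2d-2,2d[$, specified in Section 7. All estimates hold for small $\lambda$, uniformly in $E\in I$. Distances refer to the maximum norm, and $\Lambda^+$ is the $1$-neighbourhood of $\Lambda$.

Fix $0<\kappa\le2^{-d}/(1000d)$ such that $(1+\kappa)^{n_*}=60$ for an integer $n_*$. Then fix a small $a>0$. Let $H_0$ be the adjacency operator of $\mathbb Z^d$, and set
$$g=(H_0-E-i0)^{-1}(0,0),\qquad q_0=\lambda^{1/(400d)},\qquad b=q_0^{20a},\qquad \zeta_*=\frac{b}{(1-b)g}.$$
We have $\operatorname{Im}g>0$.

Each step of the construction has a parameter $q\le q_0$, and we put $m=q^{-a}$. We write $X\prec Y$, or $X=O_\prec(Y)$, if $|X|\le m^CY$ with an exponent $C$ depending only on $d$. Thus constants, $\log q^{-1}$ and $b^{-1}$ are $\prec1$. We take $a$ so small that every factor $m^C$ which occurs is less than $q^{-\kappa/2}$. A quantity is *polynomial* if it is at most $q^{-A}$, and *negligible* if it is at most $\exp(-cq^{-1/4})$, where $A,c>0$ do not depend on $q$ or $\lambda$.

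### Deciding a port

A *configuration* is a partition of $\mathbb Z^d$ into open sites, closed sites and a set $T$ of *ports*, together with complex potentials $\zeta_x$, $x\in T$. We always assume
$$|\zeta_x-\zeta_*|\le q_0^{1/4},\tag{S1}$$
so that $\Gamma_x:=-\operatorname{Im}\zeta_x\asymp|\zeta_x|\asymp b$. The operator $H$ of the configuration is the adjacency operator on the non-closed sites, plus $\zeta$. Its Green function $G=(H-E)^{-1}$ will always be bounded, and we extend it by zero to closed sites. By Ward's identity $G-G^*=2iG^*\Gamma G$, the symmetric matrix
$$S=1+2i\,\Gamma^{1/2}G\,\Gamma^{1/2}$$
is unitary on $\ell^2(T)$. For $x\neq y$ put $P_{xy}=|S_{xy}|^2$ and $B_{xy}=S_{xy}^2$, and let $P$ and $B$ have zero diagonal. Put $w_x=\sum_yP_{xy}=1-|S_{xx}|^2$.

To *decide* a port $z$ is to declare it closed or open. Set $u_z=1$ in the first case and $u_z=\bar\zeta_z/\zeta_z$ in the second. If the ports in $R$ are decided and $Z=(u-S|_R)^{-1}$ exists, the resolvent identity gives
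$$G'=G+2i\,G\Gamma^{1/2}Z\Gamma^{1/2}G,\qquad S'=(S+SZS)|_{T\setminus R}.\tag{3.1}$$
For a single port, $Z$ is the number $\tau_z=(u_z-S_{zz})^{-1}$. Since $|u_z|=1$, we have $|\tau_z|^2w_z=1+2\operatorname{Re}(\tau_zS_{zz})$.

Every port carries an independent *coin*, which shows "closed" with probability $b$. Define the *mismatch*
$$\mu_z=S_{zz}-(1-b)-b\,\bar\zeta_z/\zeta_z=\frac{2i\Gamma_z}{\zeta_z}\,(\zeta_zG_{zz}-b).$$
If $z$ is decided by its coin, then $\mathbb E\tau_z=-\mu_z\tau^c\tau^o$, where $\tau^c,\tau^o$ are the two values of $\tau_z$. For $\mu_z=0$ one computes $w_z=b(1-b)|1-\bar\zeta_z/\zeta_z|^2$ and $|\tau^c\tau^o|=\mathbb E|\tau_z|^2=1/w_z$. Hence, whenever $|\mu_z|\le q^{1/3}$,
$$w_z\asymp b,\quad |\tau_z|\le \frac Cb,\quad |\mathbb E\tau_z|=\frac{|\mu_z|}{w_z}+O_\prec(|\mu_z|^2),\quad \mathbb E|\tau_z|^2=\frac1{w_z}+O_\prec(|\mu_z|).\tag{3.2}$$

For real $f\in\ell^2(T)$ and real $v\in\ell^1(T)$ put
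$$\mathcal D(f)=\tfrac12\sum_{x,y}P_{xy}(f_x-f_y)^2,\qquad \mathcal G(v)=\sup_f\,\big(2\langle v,f\rangle-\mathcal D(f)\big).$$

**Lemma 3.1.** *Let the port $z$ be decided. Let $F$ be a real function on $T$ and $f$ its restriction to $T\setminus\{z\}$. Put*
$$\bar f_z=w_z^{-1}\sum_xP_{zx}f_x,\quad \phi_x=S_{xz}(f_x-\bar f_z),\quad V_z=\sum_{x\ne z}|\phi_x|^2,\quad \Xi_z=\sum_{x,y\ne z}\overline{S_{xy}}\,\phi_x\phi_y .$$
*Then $|\Xi_z|\le V_z$, and the new form satisfies*
$$\mathcal D'(f)+w_z(F_z-\bar f_z)^2=\mathcal D(F)-2\operatorname{Re}(\tau_z\Xi_z).$$

*Proof.* The bound follows from $\|S\|=1$. Expand $|S_{xy}+\tau_zS_{xz}S_{zy}|^2$, and expand $(f_x-f_y)^2$ around $\bar f_z$. By unitarity, $\sum_{y\ne z}\overline{S_{xy}}S_{zy}=-\overline{S_{xz}}S_{zz}$. Hence the contribution of the pairs $x,y\neq z$ increases by
$$\big(|\tau_z|^2w_z-2\operatorname{Re}(\tau_zS_{zz})\big)V_z-2\operatorname{Re}(\tau_z\Xi_z)=V_z-2\operatorname{Re}(\tau_z\Xi_z).$$
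The pairs containing $z$ contribute $V_z+w_z(F_z-\bar f_z)^2$ to $\mathcal D(F)$. $\square$

### Regular configurations

Our second standing assumption says that the network conducts as well as the lattice, up to a constant $C_*\le b^{-2}$:
$$\text{every }f\in\ell^2(T)\text{ has an extension }\Phi\in\ell^2(\mathbb Z^d)\text{ with }\|\nabla\Phi\|^2\le C_*\mathcal D(f).\tag{S2}$$
Our steps will change $\zeta$ and $C_*$ by summable amounts, so (S1) and (S2) persist.

A configuration is *$q$-regular* if

- **(R1)** distinct ports have distance at least $q^{-3}$;
- **(R2)** $|\mu_x|\le q^{1/2}$ for all $x$;
- **(R3)** $\sum_{y\ne x}|S_{xy}|^4\le q$ for all $x$;
- **(R4)** $\|B\|\le bm^{-3}$;
- **(R5)** $\mathcal G(v)\le(1+q^{2\kappa})\sum_xv_x^2/w_x+q^2\|v\|_1^2$ for all $v$.

The Green function of the lattice Laplacian is $O((1+|x|)^{2-d})$. So (S2) and (R1) imply
$$\mathcal G(v)\prec\|v\|_2^2+q^3\|v\|_1^2.\tag{3.3}$$
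Let $Q=w^{-1/2}Pw^{-1/2}$. Then $\mathcal G(v)$ is the quadratic form of $(1-Q)^{-1}$ at $w^{-1/2}v$. All powers of $Q$ have uniformly bounded row sums.

**Lemma 3.2.** *If (R1) and (R2) hold and $|S_{xy}|\le q^2$ for $x\ne y$, then (R3) and (R5) hold.*

*Proof.* (R3) is clear. Write $(1-Q)^{-1}=1+Q+Q(1-Q)^{-1}Q$. The entries of $Q$ are $\prec q^4$. The last term is positive semi-definite, and its diagonal entries are $\prec q^3$ by (3.3). So all its entries are $\prec q^3$. $\square$

### Locality

A Green function, or its configuration, is *$(r,W)$-local* if $|G(x,y)|\le We^{-|x-y|/r}$. We always take $r\ge q^{-4}$ polynomial and $m^{1/60}\le\log W=O(m)$. Then $W$ exceeds every polynomial quantity, and a negligible quantity times $W^C$ is negligible.

**Lemma 3.3.** (a) *Let two configurations differ only on a finite set $\Lambda$. Let $\iota$ be the projection onto the non-closed sites outside $\Lambda$. Then*
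$$\iota G'=G\iota+G\Theta G',\qquad \iota(G'-G)\iota=\iota G\,\mathfrak T\,G\iota,$$
*where $\Theta,\mathfrak T$ are supported in $\Lambda^+\times\Lambda^+$, with $\|\Theta\|\le C$ and $\|\mathfrak T\|\le C(1+\|G'\|)$.*

(b) *If $G$ is $(r,W)$-local and $\|Z\|\le N$ in (3.1), with $N\geq1$ polynomial, then $G'$ is $(rNm^2,W^C)$-local.*

(c) *Let $H$ be an adjacency operator on a subset of $\mathbb Z^d$ plus a bounded complex potential. Suppose that for each site $y$ of this subset there is a second such operator $H_y$ with an $(r,W)$-local Green function $G_y$. Suppose also that $H_y$ and $H$ agree at $y$, and that $G_y(x,y)$ is negligible for $x$ within distance one of the sites where they differ. Then $H-E$ is invertible, and $G(x,y)-G_y(x,y)$ is a negligible multiple of $e^{-|x-y|/4r}$.*

*Proof.* (a) Put $\Theta=H\iota-\iota H'$. This gives the first identity. Inserting its transpose into it gives the second.

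(b) Let $\varphi$ be real, bounded and $1$-Lipschitz. The operator $e^{t\varphi}Se^{-t\varphi}$ is unitary for imaginary $t$, and has norm at most $W^2$ for $|\operatorname{Re}t|\le1/2r$. The three lines theorem and Cauchy's estimate give $\|e^{t\varphi}Se^{-t\varphi}-S\|\le C|t|r\log W$ for $|t|\le c/(r\log W)$. Hence $\|e^{t\varphi}Ze^{-t\varphi}\|\le2N$ for $t=1/(rNm^2)$. Now use (3.1).

(c) Applying $H-E$ to the matrix $(G_y(x,y))_{x,y}$ gives the identity plus an error. The error is both negligible and $O(We^{-|x-y|/r})$, so it is a negligible multiple of $e^{-|x-y|/2r}$. A Neumann series gives a right inverse. Its transpose is a left inverse. $\square$

### Local modifications

Consider an $(r,W)$-local configuration and a polynomial length $L\ge rq^{-1/2}$. Let $\Lambda$ have diameter at most $2mL$. Let $U$ be its $L/8$-neighbourhood and $\widehat U\supset U$ a cube of side at most $3mL$. Write $\mathcal D^U$ for the part of $\mathcal D$ with $x,y\in U$. For $F$ on $T\cap U$ put
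$$\mathcal N(F)=\mathcal D^U(F)+\min\big\{\|\nabla\Phi\|^2_{\widehat U}\ \big|\ \Phi=F\text{ on }T\cap U\big\}.$$
This form is positive definite modulo constants. As $d\geq3$, the Sobolev–Poincaré inequality on $\widehat U$ and Hölder's inequality give, for weights $\Pi\ge0$ on $T\cap U$,
$$\min_c\sum_x\Pi_x(F_x-c)^2\le C\|\Pi\|_{d/2}\,\mathcal N(F)\le C\|\Pi\|_{3/2}\,\mathcal N(F).\tag{3.4}$$

A *modification in $\Lambda$* decides some ports of $\Lambda$, and may open or close other sites of $\Lambda$. It is *$\delta$-admissible* if every $f$ on the remaining ports of $U$ has an extension $F$ to $T\cap U$, with $\max|F|\le\max|f|$, such that
$$\mathcal D^U(F)\le\mathcal D'^{\,U}(f)+\delta\,\mathcal N(F).$$

Suppose that ports $z_1,\dots,z_k\in\Lambda$ are decided successively, and that $\|Z\|$ stays polynomial. Then the entries of $S$ between $\Lambda$ and the complement of $U$ stay negligible. So Lemma 3.1 holds with all sums restricted to $U$, up to a negligible multiple of $\mathcal N(F)$. From now on $\bar f_z,V_z,\Xi_z$ denote the restricted quantities. Up to such an error,
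$$\mathcal D^U_k(F)+\sum_{j\le k}w_{z_j}(F_{z_j}-\bar f_{z_j})^2=\mathcal D^U(F)-\Psi_k(F),\qquad \Psi_k=2\sum_{j\le k}\operatorname{Re}(\tau_{z_j}\Xi_{z_j}).\tag{3.5}$$
Choosing $F_{z_j}=\bar f_{z_j}$ for $j=k,\dots,1$, we see that $|\Psi_k|\le\delta\mathcal N$ implies $2\delta$-admissibility when $\delta$ is a power of $q$. If (R3) holds up to a constant at the time when $z$ is decided, then $\|P_{z\cdot}\|_{3/2}\le Cq^{1/3}$, and (3.4) gives
$$V_z\le Cq^{1/3}\mathcal N.\tag{3.6}$$

**Lemma 3.4.** *Let modifications be given in sets $\Lambda_i$ as above, with mutual distances at least $L/2$. Suppose that each of them, performed alone, is $\delta$-admissible and gives an $(r',W^C)$-local Green function $G_i$. Here $q\le\delta\le q^{1/70}$, and $r'\ge r$ is polynomial. Perform them all at once.*

(a) *The result is $(4r',W^C)$-local. Up to a negligible multiple of $e^{-|x-y|/4r'}$, the new entry $S'_{xy}$ equals that of the $i$-th modification if $x,y\in U_i$, and equals $S_{xy}$ otherwise.*

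(b) *Every $f\in\ell^2$ on the remaining ports has an extension $F\in\ell^2(T)$ with $\mathcal D(F)\le(1+O_\prec(\delta))\mathcal D'(f)$. So $C_*$ and $\mathcal G$ grow at most by this factor.*

*Proof.* By Lemma 3.3(a), $|G_i-G|(x,y)\le W^Ce^{-\operatorname{dist}(x,\Lambda_i)/r}$. Apply Lemma 3.3(c), with $G_y=G_i$ if $\operatorname{dist}(y,\Lambda_i)<L/4$, and $G_y=G$ if there is no such $i$. This gives (a).

For (b), extend $f$ in each $U_i$ by admissibility, and extend $F$ to $\Phi$ by (S2). The errors in (a), and the conductances between decided ports of $\Lambda_i$ and the complement of $U_i$, contribute a negligible multiple of $\|\nabla\Phi\|^2$. Each site lies in $O(m^d)$ of the cubes $\widehat U_i$. Hence $\sum_i\mathcal N_i(F)\prec\mathcal D(F)$, and $\mathcal D(F)\le\mathcal D'(f)+O_\prec(\delta)\mathcal D(F)$. $\square$

The first line of this proof also shows that $\|G_i\|\le W^C$ already implies locality with $r'=mL$.

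### Probabilistic tools

Let $X_j$ be a finite adapted sequence, and let $\mathbb E_j$ denote expectation conditioned on the past of $X_j$. Put $\mathcal M_k=\sum_{j\le k}(X_j-\mathbb E_jX_j)$ and let $t\ge1$.

**(F)** [Tro11] Let the $X_j$ be matrices with at most $N$ rows and columns, with $\|X_j\|\le R$. Suppose that $\sum_j\mathbb E_jX_jX_j^*$ and $\sum_j\mathbb E_jX_j^*X_j$ have norm at most $V$. Then $\max_k\|\mathcal M_k\|\le Ct(R+\sqrt V)$, except with probability $2Ne^{-t}$.

**(BT)** [BT08, Theorem 2.1] Let the $X_j$ be scalars and $v>0$. With probability at least $1-4e^{-t}$, there is no $k$ with $\sum_{j\le k}(|X_j|^2+\mathbb E_j|X_j|^2)\le v$ and $|\mathcal M_k|^2\ge Ctv$.

Divide $\mathbb Z^d$ into cubes of side $L$, called *cells*. They fall into $2^d$ classes, such that two cells of one class have distance more than $L$.

**Lemma 3.5.** *Attach independent finite-valued variables to the sites. Consider events of probability at most $\varrho$, each depending on a set of diameter at most $L$, such that at most $N$ of them depend on any one cell. Suppose $\varrho'=N\varrho^{1/(2^d+1)}<1$. Then, treating the classes in turn, one can replace the values in some cells so that none of the events occurs. Given the earlier classes, the cells of a class are replaced independently, each with probability at most $\varrho'$.*

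*Proof.* After $j$ classes have been fixed, we require every event to have conditional probability at most $\varrho^{1-j/(2^d+1)}$. Each event depends on at most one cell of the next class. By Markov's inequality, the true values in a cell violate the next requirement with probability at most $\varrho'$. In that case we substitute values which satisfy it. In the end all conditional probabilities are less than one, hence zero. $\square$

Whenever we substitute values, we take the first acceptable choice in a fixed order. This makes all constructions measurable.

## 4. Deciding the ports in one cube

In this section we decide most ports of one cube by their coins. Put $D=q^{-4d\kappa}$ and $K=D^2$.

**Proposition 4.1.** *Consider an $(r,W)$-local configuration which satisfies (R3)–(R5) with the numbers $q$, $m^{-3}$, $q^{2\kappa}$, $q^2$ doubled. Suppose $|\mu_x|\le\delta$ for all $x$, where $q^{1/2}\le\delta\le q^{2/5}$. Let $T'\subset T$ satisfy*
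$$\theta_x:=\sum_{y\in T'}P_{xy}\ge b^2/K\qquad\text{for all }x\in T\setminus T'.$$
*Let $\Lambda$ be a cube of polynomial side $L\ge rq^{-1/2}$, and decide the ports of $\mathcal A=\Lambda\cap T\setminus T'$ by their coins. With probability at least $1-e^{-m}$, the following hold on the remaining ports:*

1. $\|Z\|\le K^2$;
2. $|\mu'_x|\le K^2\delta$;
3. $\theta'_x\ge\theta_x-q^{1/5}$ *for* $x\notin T'$;
4. $\sum_{y\ne x}|S'_{xy}-S_{xy}|^4\prec q^{1+2\kappa}$;
5. $\|B'-B\|\le bm^{-5}$;
6. *the modification is $q^{1/7}$-admissible.*

*Proof.* The result does not depend on the order of the decisions. We choose each time a uniformly distributed element $z$ of the set $\mathcal A_k$ of ports of $\mathcal A$ still undecided after $k$ steps. A conditional expectation is then $|\mathcal A_k|^{-1}$ times a sum over $z$, and $\sum_k|\mathcal A_k|^{-1}=O(\log q^{-1})$. So, to apply (F), it suffices to bound the size of an increment, the sum over $z$ of its second moments, and the sum over $z$ of its means. We call these the *jump*, the *variance* and the *drift*. Increments of a quantity attached to a port are set to zero from the step at which this port is chosen.

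Let $Z_k$ belong to the set $R$ decided in the first $k$ steps. For $x\in\mathcal A_k$ put $\psi_x=\delta_x+Z_kS^{(0)}\delta_x$, where $S^{(0)}$ is the initial matrix, and let $N_x=\|\psi_x\|^2$. By block inversion, deciding $z$ has the effect
$$\Delta Z=\tau_z\psi_z\psi_z^{\mathsf T},\qquad \Delta\psi_x=\tau_zS_{xz}\psi_z,\qquad \Delta S_{xy}=\tau_zS_{xz}S_{zy},$$
where $S$ is the current matrix. Unitarity gives $Z_kS^{(0)}1_{T\setminus R}S^{(0)*}Z_k^*=Z_ku+(Z_ku)^*-1$. Hence
$$\Big\|\sum_{z\in\mathcal A_k}\psi_z\psi_z^*\Big\|\le1+2\|Z_k\|.\tag{4.1}$$

We stop at the first time at which one of the following bounds fails:
$$\|Z_k\|\le K^2,\quad N_x\le K^{5/4},\quad|\mu_x|\le q^{1/3},\quad\sum_{y\ne x}|S_{xy}|^4\le3q,\quad\|B\|\le3bm^{-3},\quad|\Psi_k|\le q^{1/7}\mathcal N.$$
We show that, with the required probability, all of them still hold at the stopping time. Then the process is never stopped. As long as $\|Z_k\|\le K^2$, changes outside $U\times U$ are negligible. So there are only polynomially many martingales to control, each of polynomial dimension. We use (F) and (BT) with $t=2m$.

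*Step 1: $\theta$, $N$, $\mu$ and $Z$.* We have $\Delta\mu_x=\tau_zS_{xz}^2$ and
$$\Delta\theta_x=2\operatorname{Re}\Big(\tau_zS_{xz}\sum_{y\in T'}\overline{S_{xy}}S_{zy}\Big)+|\tau_z|^2P_{xz}\theta_z,$$
$$\Delta N_x=2\operatorname{Re}\big(\tau_zS_{xz}\langle\psi_x,\psi_z\rangle\big)+|\tau_z|^2P_{xz}N_z .$$
By unitarity and (4.1), the two inner products have $\ell^2$-norm $O(K^2)$ as functions of $z$. Moreover $|S_{xz}|\le2q^{1/4}$. So both martingale parts are $\prec K^2q^{1/4}$, and by (3.2) the terms linear in $\tau_z$ have drift $\prec K^2q^{1/3}$. The martingale part of $\mu_x$ is $\prec q^{1/2}$.

For a time-dependent function $h\geq0$ put
$$\mathcal P_kh(x)=\sum_{j<k}|\mathcal A_j|^{-1}\sum_{z\in\mathcal A_j}w_z^{-1}P_{xz}h_z ,$$
where each term is evaluated at time $j$. Using (3.2) again, we obtain
$$|\theta_x(k)-\theta_x(0)-\mathcal P_k\theta(x)|\le q^{1/5},\quad N_x(k)\le2+\mathcal P_kN(x),\quad|\mu_x(k)|\le m^C\delta+\mathcal P_k|\mu|(x).\tag{4.2}$$
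The first inequality gives assertion 3. It also gives $\mathcal P_k\theta\le\theta(k)-b^2/2K$ on $\mathcal A_k$. By induction on $k$, any $h$ with $h(k)\le\alpha+\mathcal P_kh$ on $\mathcal A_k$ therefore satisfies
$$h(k)\le2\alpha Kb^{-2}\,\theta(k)\le2\alpha Kb^{-2}.$$
Thus $N_x\prec K$ and $|\mu_x|\prec K\delta$ on $\mathcal A_k$. Another use of (4.2) gives $|\mu_x|\prec K\delta$ for all ports, which proves assertion 2.

By (4.1), $Z$ has jump $\prec K^{5/4}$, variance $\prec K^{13/4}$ and drift $\prec K^2q^{1/3}$. So $\|Z_k\|\prec K^{13/8}$, which proves assertion 1.

*Step 2: the matrix $B$.* Let $S^\circ$ be the off-diagonal part of $S$, so that $\|S^\circ\|\le2$. Let $s$ be its column $z$. The increment of $B$ is the off-diagonal part of
$$2\tau_z\operatorname{diag}(s)\,S^\circ\operatorname{diag}(s)+\tau_z^2\,B\delta_z\delta_z^{\mathsf T}B .$$
Since $\|s\|_\infty^2\le 2q^{1/2}$ and $\sum_zP_{xz}\le1$, jump and variance are $\prec q^{1/2}$. The drift of the first term is the entrywise product of $2S^\circ$ and $S^\circ\operatorname{diag}(1_{\mathcal A_k}\mathbb E\tau)S^\circ$, which has norm $\prec q^{1/3}$. The drift of the second has norm at most $C\|B\|^2/b\le Cbm^{-6}$. This proves assertion 5.

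*Step 3: the Dirichlet form.* Represent quadratic forms by matrices, using the scalar product $\mathcal N$ on functions modulo constants. The increment $X$ of $\Psi$ satisfies $\pm X\le2|\tau_z|V_z$. Hence $X^2\le4|\tau_z|^2\|V_z\|V_z$. By (3.6) we have $\|V_z\|\le Cq^{1/3}$, and by (3.5) we have $\sum_zV_z\le2\mathcal D_k^U\le4\mathcal N$. So jump, variance and drift are $\prec q^{1/3}$. Thus $|\Psi_k|\prec q^{1/6}\mathcal N$, which proves assertion 6.

*Step 4: the rows.* Before the stopping time, Lemma 3.4(b) and the bound on $\mu$ show that (R5) holds with $3q^{2\kappa}$ and $3q^2$. Since $\mathcal G(wf)\ge\sum_xw_xf_x^2+\langle f,Pf\rangle$, it follows that
$$\langle f,Pf\rangle\le3q^{2\kappa}\|f\|_2^2+3q^2\|f\|_1^2 .$$
Take $f=P\delta_x+P^2\delta_x$. All entries are non-negative, so the left side is at least $2\|P^2\delta_x\|_2^2$. We conclude that
$$\|P^2\delta_x\|_2^2\le Cq^{1+2\kappa}.\tag{4.3}$$

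Fix $x$ and regard $y\neq x$ as a vector index. The drift of the row $S_{x\cdot}$ has $\ell^2$-norm $\prec q^{1/3}$, so it contributes $O_\prec(q^{4/3})$ to assertion 4. Apply (BT) to each entry, with dyadic values of $v$. Up to a negligible error, the martingale part $\mathcal M_y$ satisfies
$$|\mathcal M_y|^2\prec\sum_j|\Delta_jS_{xy}|^2+\sum_j\mathbb E_j|\Delta_jS_{xy}|^2 .$$
By (4.3), the second sum has $\ell^2$-norm $\prec q^{1/2+\kappa}$. The difference of the two sums is a vector martingale with jump $\prec q$ and variance $\prec q^2$, so its norm is $\prec q$. Hence $\sum_y|\mathcal M_y|^4\prec q^{1+2\kappa}$. This proves assertion 4, and with it the last of the stopping bounds. $\square$

## 5. Thinning out the ports

In this section we reduce the density of the ports by the factor $K$ and improve the parameter $q$.

**Proposition 5.1.** *The procedure below turns a $q$-regular, $(r,W)$-local configuration into a $q^{1+\kappa}$-regular, $(r/q,W^C)$-local one. The potentials move by at most $q^{1/3}$, and $C_*$ grows at most by the factor $1+q^{1/100}$.*

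*Proof.* We use cells of side $L=\lceil r/q\rceil$.

*Step 1: choice of the surviving ports.* Call distinct ports $x,y$ *partners* if $|x-y|<q^{-3-3\kappa}$ or $|S_{xy}|^4>q/D$. By (R1) and (R3), a port has at most $2D$ partners. Using new independent variables, *mark* every site with probability $1/K$. Let $T'$ consist of the marked ports without a marked partner.

Let $n\prec1$ be the integer chosen in Step 4. We require, for all $x\in T$,
$$\sum_{y\in T'}\sum_{j=1}^{2n}(Q^j)_{xy}\prec\frac1K,\qquad\sum_{\substack{y\in T'\setminus\{x\}\\ y\text{ no partner of }x}}|S_{xy}|^4\prec\frac qD,\qquad\sum_{y\in T'}P_{xy}\ge\frac{w_x}{4K}.\tag{5.1}$$
Each requirement fails with probability at most $e^{-m^2}$. For the first two, apply Bernstein's inequality to the sums over all marked $y$. Their terms are $\prec q^{1/2}$ and at most $q/D$, respectively. The third sum has mean at least $w_x/2K$. The squares of its changes under a change of one mark add up to at most $(2D+1)^2q$, so McDiarmid's inequality applies.

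Terms with $|x-y|>L/4$ are negligible. By Lemma 3.5 we obtain (5.1) everywhere after replacing the marks in some cells, each with conditional probability at most $e^{-m}$.

*Step 2: the decisions.* Treat the $2^d$ classes of cells in turn. In each cell of the current class, look at the coins of the ports outside $T'$. If the resulting modification, performed alone, satisfies assertions 1–6 of Proposition 4.1, accept it. Otherwise substitute an outcome which does. Given the past, substitutions occur independently, with probability at most $e^{-m}$. Combine the modifications of the class by Lemmas 3.3(b) and 3.4.

Each class multiplies the bound on the mismatch by at most $2K^2$, and $r$ by at most $K^3$. By the choice of $\kappa$, the mismatch stays below $q^{2/5}$ and the locality length below $rq^{-1/2}$. Assertions 2–6 preserve the other hypotheses of Proposition 4.1 through all classes. In the end the set of ports is $T'$.

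*Step 3: adjustment of the potentials.* Replace $\zeta$ by $\zeta+\eta$. Since $\|G|_{T'}\|\le C/b$, the quantity $\zeta_xG_{xx}-b$ changes by
$$G_{xx}(1-\zeta_xG_{xx})\big((1-\mathcal B)\eta\big)_x+O_\prec(\|\eta\|_\infty^2),\qquad\mathcal B_{xy}=\frac{\zeta_xG_{xy}^2\,1_{x\neq y}}{G_{xx}(1-\zeta_xG_{xx})}.$$
The absolute row sums of $\mathcal B$ are bounded by a constant, and $\|\mathcal B\|\le C\|B\|/b\le Cm^{-3}$. A row of $\mathcal B^j$ is negligible beyond distance $jL$. By the Cauchy–Schwarz inequality, its $\ell^1$-norm is less than $1/2$ if $j$ is a large constant. So $1-\mathcal B$ has a bounded inverse on $\ell^\infty$.

We can therefore cancel the mismatch to first order with $\|\eta\|_\infty\prec q^{2/5}$. The new mismatch is $\prec q^{4/5}$. The matrices $S$ and $B$ change by $O_\prec(q^{2/5})$ in norm, and locality follows as in Lemma 3.3(b). With all Green functions restricted to $T'$, we have
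$$\mathcal D(f)=2\|\Gamma^{1/2}[G,f]\Gamma^{1/2}\|_{HS}^2,\qquad [G',f]=(1+G\eta)^{-1}[G,f]\,(1-\eta G').$$
So $\mathcal D$ changes by a factor $1+O_\prec(q^{2/5})$.

*Step 4: regularity.* (R1) and (R2) are now clear. (R3) follows from the second bound in (5.1) and assertion 4. By the first bound in (5.1) and Schur's test, the original $B$ has norm $\prec1/K$ on $T'$. With assertion 5 this gives (R4).

Steps 2 and 3 increase $\mathcal G$ at most by a factor $1+O_\prec(q^{1/7})$, and change $w$ at most by such a factor. So for (R5) it suffices to estimate the original $\mathcal G$ on $T'$. With $\bar Q=(1+Q)/2$,
$$(1-Q)^{-1}=\tfrac12\sum_{j<2n}\bar Q^j+\bar Q^n(1-Q)^{-1}\bar Q^n .$$
The first term is a polynomial in $Q$ with coefficients in $[0,1]$. By (5.1) its norm on $T'$ is at most $1+O_\prec(1/K)$.

For the second term put $v_j=\bar Q^j\delta_x$, so that $\|v_j\|_1\le C$. As long as $\|v_j\|_2^2\ge q^3$, the Cauchy–Schwarz inequality and (3.3) give
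$$\|v_j\|_2^2-\|v_{j+1}\|_2^2\ge\tfrac12\langle v_j,(1-Q)v_j\rangle\ge m^{-C}\|v_j\|_2^2 .$$
Hence $\|v_n\|_2^2\le q^3$ for a suitable $n\prec1$. By (3.3) the diagonal entries of the second term, and therefore all its entries, are $\prec q^3$. This proves (R5) with parameter $q^{1+\kappa}$. $\square$

## 6. Correction of the substituted values

After a substitution, the configuration differs from $\omega$ at some sites. In this section we restore the true status on small sets. The true status may produce a sharp resonance, so we first make sure that every wave leaving such a set is spread over many ports.

Consider a $q$-regular, $(r,W)$-local configuration with $q\le q_0^{30}$ and $\log W\le m^{1/2}$. Put $L=\lceil r/q\rceil$. Let $h$ be a set of at most $m$ sites, of diameter at most $mL$, and let $\Lambda$ be its $L/10$-neighbourhood.

Deciding a set $R\subset\Lambda$ of at most $q^{-1/9}$ ports is harmless, whatever the outcome. Indeed, the off-diagonal part of $S|_R$ has norm $O(q^{1/4-1/9})$, so
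$$Z=\operatorname{diag}(\tau_z)+O_\prec(q^{1/8}).\tag{6.1}$$
By (3.1), the entries of $S$ change by $O_\prec(q^{7/18})$, and the rows by $O_\prec(q^{7/36})$ in $\ell^2$. So $|\mu_x|\le q^{1/3}$, (R3) holds with $2q$, and $\|G\|\le W^C$. In particular (6.1) remains true when $R$ is decided in several portions. By (3.6), $|\Psi|\prec q^{2/9}\mathcal N$.

Begin by deciding the ports in $h^+$ by their coins. For the current configuration put $\varepsilon=e^{-m}$ and
$$Y=\Gamma^{1/2}1_TG1_{h^+},\qquad M=Y^*Y=\operatorname{Im}G|_{h^+},\qquad\widehat Y=Y(M+\varepsilon)^{-1/2}.$$
The matrix $M$ is real, and $\|\widehat Y\|\le1$. Let $\Pi_x$ be the squared norm of row $x$ of $\widehat Y$. Then $\sum_x\Pi_x\le|h^+|$.

**Lemma 6.1.** *By deciding at most $q^{-1/9}$ ports of $\Lambda$ in total, all by their coins, one achieves $\max_x\Pi_x\le8q^{1/10}$ with probability at least $1-e^{-m}$.*

*Proof.* We perform at most $m^4$ rounds. In each round we decide the set $X=\{x\mid\Pi_x>q^{1/10}\}$, which has $O(mq^{-1/10})$ elements. By locality and (3.1), $X$ lies within distance $rm$ of $h^+$ and of the ports decided before. So we never leave $\Lambda$.

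Let $Y_X$ consist of the rows of $Y$ in $X$. By (3.1),
$$Y'=Y+SZY_X,\qquad M'=M+2\operatorname{Re}(Y_X^{\mathsf T}ZY_X).$$
Every remaining row of $Y'(M+\varepsilon)^{-1/2}$ has norm at most $q^{1/20}+O_\prec(q^{7/36})\le2q^{1/20}$. Put
$$\Upsilon=(M+\varepsilon)^{-1/2}(M'+\varepsilon)(M+\varepsilon)^{-1/2}.$$
If $\Upsilon\ge1/2$, then $\Pi'_x\le8q^{1/10}$ for all $x$, and we stop. Otherwise we say that the round fails.

By (6.1) and (3.2), $\mathbb E\operatorname{Tr}(\Upsilon-1)\prec q^{1/8}$. Since $t-1-\log t\ge1/6$ for $t\le1/2$,
$$\log\det\Upsilon\le\operatorname{Tr}(\Upsilon-1)-\tfrac16\,1_{\{\text{the round fails}\}} .$$
But $\log\det(M+\varepsilon)$ stays in an interval of length $O(m^2)$. Hence the conditional probability that $m^3$ consecutive rounds fail is $O(1/m)$. Apply this $m$ times. $\square$

If Lemma 6.1 succeeds, we give the sites of $h$ their status in $\omega$, provided that the new Green function exists and satisfies $\|G'\|\le W^{C_1}$. In this case we say that $h$ is *corrected*. In all other cases we keep only the decisions already made. The constant $C_1$ comes from the next lemma.

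**Lemma 6.2.** *Let the finite set $\Lambda'$ contain the $L/4$-neighbourhood of $h$. Suppose that the proposed configuration agrees with $\omega$ on $\Lambda'\setminus T$, and that $\operatorname{dist}(E,\sigma(H_\omega^{\Lambda'}))\ge1/W$. Then $\|G'\|\le W^{C_1}$.*

*Proof.* Let $\psi$ be a unit vector and $\delta=\|(H'-E)\psi\|$. Taking the imaginary part of $\langle\psi,(H'-E)\psi\rangle$ gives $\|1_T\psi\|^2\le C\delta/b$. In the notation of Lemma 3.3(a), $\iota\psi=G\big(\iota(H'-E)\psi+\Theta\psi\big)$. So outside the $L/5$-neighbourhood of $h$, the norm of $\psi$ is at most $W^C\delta$, up to a negligible term.

If $\delta<W^{-C_1}$, the restriction of $\psi$ to $\Lambda'\setminus T$ therefore has norm at least $1/2$. Its image under $H^{\Lambda'}_\omega-E$ has norm at most $W^C\delta^{1/2}$, up to a negligible term. For large $C_1$ this contradicts the hypothesis. So $H'-E$ is bounded below. As it equals its transpose, it is invertible. $\square$

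**Proposition 6.3.** *Apply this procedure separately to sets $h_i$ with mutual distances more than $L$, and perform all the resulting modifications. The result is $q^{1/30}$-regular and $(r/q^2,W^C)$-local. The constant $C_*$ grows at most by the factor $1+q^{1/100}$.*

*Proof.* By Lemma 3.3(a), a correction changes $S$ by $\Delta=Y\mathfrak TY^{\mathsf T}$, where $\|\mathfrak T\|\le W^C$. Both scattering matrices are unitary, so $\|M^{1/2}\mathfrak TM^{1/2}\|=\|\Delta\|\le2$. Since $\varepsilon^{1/2}W^C$ is small, it follows that
$$\Delta=\widehat Y\,\widehat{\mathfrak T}\,\widehat Y^{\mathsf T},\qquad\|\widehat{\mathfrak T}\|\le3 .$$
Hence the entries of $\Delta$ are $O(q^{1/10})$, and its rows have $\ell^2$-norm $O(q^{1/20})$. By (3.4),
$$\sum_{x,y\in U}|\Delta_{xy}|^2(F_x-F_y)^2\le C\min_c\sum_{x\in U}\Pi_x(F_x-c)^2\prec q^{1/30}\mathcal N(F).$$
With (3.5) and the Cauchy–Schwarz inequality, this shows that the whole modification is $q^{1/70}$-admissible. Apply Lemma 3.4. Afterwards the off-diagonal entries and the mismatch are $O(q^{1/10})$. By Schur's test, $B$ has changed by $O(q^{1/20})$. Lemma 3.2 completes the proof. $\square$

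## 7. The initial configuration

In this section $X\lesssim Y$ means $|X|\le(\log\lambda^{-1})^CY$. Let $G_0(x;z)$ be the convolution kernel of $G_0(z)=(H_0-z)^{-1}$, and put $\gamma=\operatorname{Im}z$.

**Lemma 7.1.** *The following hold uniformly for $\operatorname{Re}z$ in compact subsets of $]2d-2,2d[$ and small $\gamma\ge0$.*

(a) *$|G_0(x;z)|\le C(1+|x|)^{-1}$, and each $G_0(x;\cdot)$ is Lipschitz continuous.*

(b) *$|G_0(x;z)|^2\ge c|x|^{1-d}$ if $|x|$ is large and $\gamma|x|$ is bounded.*

(c) *Let $\gamma\asymp\lambda$. The Fourier transforms of $G_0(x;z)$ and of $G_0(x;z)^2$ have $L^1$-norm $\lesssim1$. The second is $\lesssim\lambda^{-1/2}$ pointwise.*

*Proof.* The symbol $e(k)=2\sum_j\cos k_j$ has negative definite Hessian on $\{e>2d-2\}$. So the level surfaces in this region are convex and have positive curvature. Cut off smoothly in $e$ near $\operatorname{Re}z$. The rest of the Fourier integral decays rapidly. By the coarea formula and stationary phase [Hör83, §7.7], the main part equals
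$$|x|^{(1-d)/2}\sum_\pm\int\frac{a_\pm(e)\exp(\pm i|x|h(e))}{e-z}\,de .$$
Here $|x|h(e)$ is the support function of the level surface at $x$. It is analytic in $e$, and $h'\neq0$. The $a_\pm$ are test functions with bounds uniform in $x$, and $|a_\pm(\operatorname{Re}z)|\ge c$ for large $|x|$.

Take $h$ as the variable of integration. Each integral is then the Fourier transform of a test function divided by $h-h(z)$, that is, the convolution of a Schwartz function with a one-sided exponential. So it is bounded. As $|x|\to\infty$ with $\gamma|x|$ bounded, one of the integrals tends to zero and the other stays away from zero. This gives (b) and the bound in (a). Lipschitz continuity follows from the coarea formula.

The $L^1$-bounds in (c) also follow from the coarea formula and Young's inequality. The transform of $G_0^2$ at $k$ is the average over $k'$ of $(e(k')-z)^{-1}(e(k-k')-z)^{-1}$. If all $k_j$ are within $1/2d$ of $\pi$, then $|e(k')+e(k-k')|\le1$, so one factor is bounded. Otherwise we write both factors as time integrals and obtain the bound
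$$\iint e^{-\gamma(t+t')}\prod_{j}\big|J_0(2|t+t'e^{ik_j}|)\big|\,dt\,dt'\le C\iint\frac{e^{-\gamma(t+t')}\,dt\,dt'}{(t+t')^{1/2}(1+|t-t'|)}\lesssim\lambda^{-1/2},$$
where $J_0$ is the Bessel function. $\square$

**Lemma 7.2.** *Let $k_0\in\mathbb N$. The energies $E\in\,]2d-2,2d[$ with $\sup_{|F|\le k_0}\|(G_0(E+i0)|_F)^{-1}\|<\infty$ form an open set of full measure.*

*Proof.* By Lemma 7.1(a), $G_0(x;z)$ is continuous in $z$ uniformly in $x$. So the set is open. For finite $F$, the analytic function $\det G_0(z)|_F$ does not vanish for $\gamma>0$. Hence, for almost every $E$, the boundary values of all these determinants are non-zero. Any sequence of sets of size at most $k_0$ has a subsequence along which each difference of points is constant or tends to infinity. Along it the matrices converge to a block diagonal matrix with invertible blocks. $\square$

The integer $k_0$ is fixed in Section 8 and depends only on $d$. We let $I$ be a compact subset of this open set, of measure more than $2-\epsilon/4$. The bound on the inverses is uniform for $z$ near $I$ with $\gamma\ge0$.

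We realise $\omega$ as follows. Put
$$\sigma=\lambda^{9/10},\qquad\sigma'=\lambda^{1/10}/b,\qquad s=\lambda^{-1/(100d)}=q_0^{-4}.$$
Each site is a *seed* with probability $\sigma$, and a seed is a *candidate* with probability $\sigma'$. Each site has a coin and a spare coin, both showing "closed" with probability $b$. All these variables are independent.

Let $\mathcal I$ be the set of seeds with no other seed within distance $s$, and $\mathcal C$ the set of the remaining seeds. Let $T$ be the set of candidates in $\mathcal I$. Let $V$ be the set of candidates in $\mathcal C$ whose spare coin shows "closed". The closed sites of $\omega$ are those of $V$, and those of $T$ whose coin shows "closed". Given the seeds, each seed is closed independently with probability $\sigma'b$. Since $\sigma\sigma'b=\lambda$, this is site percolation with parameter $p$.

**Proposition 7.3.** *Given $A'>0$, let $k_0$ be large enough. One can substitute the seed, candidate and spare coin variables in some cells of side $O(\lambda^{-2})$ as in Lemma 3.5, with $\varrho'\le\lambda^{A'}$, so that the following holds. The configuration with closed set $V$, ports $T$ and potentials $\zeta_*$ is $q_0$-regular and $(q_0^{-500d},\exp q_0^{-a})$-local. It satisfies (S2) with $C_*=O(1/b)$.*

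*Proof.* Put $\zeta_1=\sigma'b/((1-\sigma'b)g)$ and $z=E-\sigma\zeta_1$, so that $\gamma\asymp\lambda$. Write $G_0=G_0(z)=RU_0R$, where $R=|G_0|^{1/2}$ and $U_0$ is unitary.

We first work in a cube $\Lambda$ of side $\lceil\lambda^{-2}\rceil$. We intersect all random sets with $\Lambda$, and use the constant potential $\sigma\zeta_1$ outside. Except with probability $\lambda^{k_0/3}$, every component of $\mathcal C$, for links of length at most $s$, has at most $k_0$ points. All other estimates below fail with probability smaller than any power of $\lambda$.

Let $M\ge0$ be a Fourier multiplier and $F'$ an independent sample of rate $\alpha$ from $F\subset\Lambda$. Then (F) gives
$$\|M^{1/2}(1_{F'}-\alpha1_F)M^{1/2}\|\lesssim\big(\alpha M_{00}\big)^{1/2}\|M^{1/2}1_F\|+M_{00}.\tag{7.1}$$
We apply this with $M=R^2$, for which $M_{00}\lesssim1$ and $\|M\|\le C/\lambda$. The indicator of $\mathcal C$ is independent along each of $O(s^d)$ sub-lattices, and has mean $O(\sigma^2s^d)$. We obtain
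$$\|R1_{\mathcal I}\|^2\lesssim\lambda^{-1/10},\qquad\|R1_{\mathcal C}\|^2\lesssim s^d,\qquad\|R1_T\|^2\lesssim1/b,\qquad\|R1_V\|^2\lesssim1.\tag{7.2}$$

*Step 1: put the potential $\zeta_1$ on $\mathcal I$.* The perturbation is $Y_1=\zeta_1(1_{\mathcal I}-\sigma1_\Lambda)$. By (7.1) and (7.2), $\|RY_1R\|\lesssim\lambda^{1/20}$. So the new Green function is $G_1=RU_1R$, with $\|U_1-U_0\|\lesssim\lambda^{1/20}$.

*Step 2: close $V$.* Given the seeds, $V$ is a sample of rate $\alpha=\lambda^{1/10}$ from $\mathcal C$. We use [Tro08, Theorem 1.1]: for a Hermitian $N\times N$ matrix $M$ with zero diagonal, and $t\ge2\log N$, such a sample satisfies
$$\big(\mathbb E\|M|_V\|^t\big)^{1/t}\le C\big(t\max|M_{xy}|+(\alpha t)^{1/2}\|M\|\big).$$
Apply this to the real and imaginary parts of the portion of $G_0|_{\mathcal C}$ which connects different components. Its entries are $O(1/s)$ and its norm is $\lesssim s^d$. So its restriction to $V$ has norm $o(1)$. By Lemma 7.2 and Step 1, $G_1|_V$ has a bounded inverse.

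For $x\in\mathcal I$, Bernstein's inequality and (7.2) give $\|1_VG_0\delta_x\|\lesssim1/s$. Hence $\|1_VG_1\delta_x\|\lesssim1/s$. The new Green function is
$$G_2=G_1-G_1(G_1|_V)^{-1}G_1=RU_2R,\qquad\|U_2\|\lesssim1 .$$
On $\mathcal I\times\mathcal I$ it satisfies $G_2(x,y)-g\delta_{xy}\lesssim1/s$.

*Step 3: replace $\zeta_11_{\mathcal I}$ by $\zeta_*1_T$.* The perturbation is $Y_2=\zeta_*(1_T-\sigma'1_{\mathcal I})+(\sigma'\zeta_*-\zeta_1)1_{\mathcal I}$. By (7.1) and (7.2), $\|RY_2R\|\lesssim b^{1/2}$. So the final Green function is $G_3=RU_3R$, with $\|U_3-U_2\|\lesssim b^{1/2}$. Collecting the three steps, we have, for $x\in T$,
$$\|G_3\|\lesssim\lambda^{-1},\qquad\|1_T(G_3-G_0)\delta_x\|\lesssim1,\qquad\|1_TG_0\delta_x\|\lesssim b^{-1/2}.\tag{7.3}$$

We also claim that
$$G_3(x,y)-(1-b)g\,\delta_{xy}\lesssim1/s\qquad\text{for }x,y\in T.\tag{7.4}$$
To see this, change the potentials on $\mathcal I$ one at a time, in random order. If $v_x$ is the current potential, call $G_{xy}-\delta_{xy}\,g/(1+v_xg)$ a *deviation*. Initially all deviations on $\mathcal I\times\mathcal I$ are at most some $\delta\lesssim1/s$. Stop when one exceeds $2\delta$.

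Treating the site $u$ changes $G_{xy}$ by $-tG_{xu}G_{uy}$, where $t=\Delta v/(1+G_{uu}\Delta v)$. We have $|t|\le Cb$ and $\mathbb E|t|^2\le C\sigma'b^2$. By the choice of $\zeta_1$, the mean of $t$ vanishes if the deviation at $(u,u)$ does. As $\partial t/\partial G_{uu}=-t^2$, we get $|\mathbb Et|\le C\sigma'b^2\delta$. Ward's identity bounds $\sum_u|G_{xu}|^2$, summed over the untreated sites, by $C/(\sigma'b)$. So the steps with $u\ne x,y$ have jump and variance $O(b\delta^2)$, and drift $O(b\delta)$. The steps with $u\in\{x,y\}$ multiply the deviation by $1+O(b)$. By (F) the process is never stopped, which proves (7.4).

Two more properties hold with the same probability. First, (7.1) and Lemma 7.1(c) show that the matrix $(G_0(x-y)^2)_{x,y\in T}$ has norm $\lesssim1$. Second, by Chernoff's bound on each sub-lattice, every cube of side $\lfloor1/\lambda\rfloor$ in $\Lambda$ contains $\asymp n:=\lambda^{1-d}/b$ ports.

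*Step 4: the whole lattice.* By Lemma 3.5 we can arrange that all these properties hold for every translate of $\Lambda$. By the Combes–Thomas estimate, $G_3$ decays exponentially on the scale $\lambda^{-1.1}$. Lemma 3.3(c), with a cube centred at $y$, shows that the configuration on $\mathbb Z^d$ is local and inherits the estimates.

Now (R1) is clear. (R2), (R3) and (R5) follow from (7.4) and Lemma 3.2, once (S2) is known. By (7.3), $P$ and $B$ differ from the corresponding matrices built from $G_0$ by matrices with absolute row sums $\lesssim b^{3/2}$. Hence $\|B\|\lesssim b^{3/2}=bm^{-10}$, which gives (R4).

It remains to prove (S2). Let $\Lambda_0$ be a cube of side $2\lfloor1/\lambda\rfloor$. By Lemma 7.1(b), the conductances built from $G_0$ are at least $cb^2\lambda^{d-1}\asymp b/n$ between any two ports of $\Lambda_0$. Therefore
$$\mathcal D^{\Lambda_0}(f)\ge cb\,\min_{c'}\sum_{x\in T\cap\Lambda_0}(f_x-c')^2 .$$
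Average $f$ over the ports in each cube of a grid of side $\lfloor1/\lambda\rfloor$, and let $\Phi_0$ interpolate these averages multilinearly. The last inequality gives
$$\sum_{x\in T}(f_x-\Phi_0(x))^2\le C\mathcal D(f)/b,\qquad\|\nabla\Phi_0\|^2\le C\lambda^{2-d}\mathcal D(f)/(nb)\le C\mathcal D(f).$$
Let $\Phi=f$ on $T$ and $\Phi=\Phi_0$ elsewhere. Then $\|\nabla\Phi\|^2\le C\mathcal D(f)/b$. $\square$

## 8. Iteration & absolutely continuous spectrum

In this section we prove Theorem 2.1.

### The iteration

Put $q_k=q_0^{2^k}$, $m_k=q_k^{-a}$ and $A=500d+60n_*+120$. Cycle $k\ge0$ begins with a $q_k$-regular, $(q_k^{-A},e^{m_k})$-local configuration. For $k=0$ we take it from Proposition 7.3.

A site is an *error* if it lies within distance $s$ of a cell substituted in Proposition 7.3, or was decided by a substituted outcome, and has not been corrected since. Outside the errors, the open and closed sites agree with $\omega$, and the status in $\omega$ of a port is given by its coin. The coins of the current ports have never been looked at, so they are independent of the past.

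In cycle $k$ we apply Proposition 5.1 exactly $n_*$ times, and reach the parameter $q=q_k^{60}$. Then we split the errors into components, using links of length at most the $L$ of Section 6. We apply Proposition 6.3 to all components with at most $m_k^{1/2}$ sites.

The result is $q_{k+1}$-regular. The length $r$ has grown at most by the factor $q_k^{-A}$, and $\log W$ by a constant factor. So the next cycle can begin. Over all cycles the potentials move by $O(q_0^{1/3})$ and $C_*$ at most doubles. Thus (S1) and (S2) always hold. All lengths used are deterministic and independent of $E$.

### Resonances

Fix a grid of side $\lfloor L/10\rfloor$. For a possible component $h$, let $\Lambda'(h)$ be the union of the grid cubes which meet its $L/4$-neighbourhood. This set contains no error outside $h$. For a given site $x$, the components $h\ni x$ with $|h|\le m_k^{1/2}$ give rise to at most $\exp(Cm_k^{1/2})$ different sets $\Lambda'$. Call $x$ *$k$-resonant* if $\operatorname{dist}(E,\sigma(H^{\Lambda'}_\omega))<e^{-m_k}$ for one of them.

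For fixed $\omega$ and $\Lambda'$, this inequality holds on a set of energies of measure at most $2|\Lambda'|e^{-m_k}$. The probability of resonance is periodic in $x$. By Markov's inequality, outside a set of energies of measure $e^{-m_k/3}$, every site is $k$-resonant with probability at most $e^{-m_k/3}$.

Let $\mathcal E_+$ be $I$ with all these sets removed. For small $\lambda$ its measure exceeds $2-\epsilon/2$. We put $\mathcal E=\mathcal E_+\cup(-\mathcal E_+)$ and take $E\in\mathcal E_+$ from now on.

### The errors become rare

Let $\mathfrak E_k$ be the set of errors, and $T_k$ the set of ports, after cycle $k$.

**Lemma 8.1.** *Given $A_1>0$, one can choose $k_0$ such that $\mathbb P\{x\in\mathfrak E_k\}\le q_k^{A_1}$ for all $x$ and $k$.*

*Proof.* An *accident* is a substitution in a cell, or a failure in Lemma 6.1. We locate it at the first site of the cell or component. The initial substitutions count as accidents of cycle $0$. By successive conditioning, the probability that several specified accidents all occur is at most the product of their individual bounds. These bounds are $\lambda^{A'}$ for the initial accidents, and $e^{-m_j}$ for the other accidents of cycle $j$.

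Put $\ell_k=q_k^{-3A}$. This exceeds $10mL$ for every $m$ and $L$ used up to cycle $k$. Fix $j_*$ with $2^{j_*}\ge12dA/a$, so that $m_k^{1/2}\ge\ell_{k-j_*}^{2d}$. Put $n_0=2^{j_*+2}$. Call $(k,x)$ a *leaf* if $x$ is $k$-resonant, or if an accident of some cycle $j\in\,]k-j_*,k]$ lies within distance $\ell_k$ of $x$.

Suppose that $x\in\mathfrak E_k$ and that $(k,x)$ is not a leaf. Then $k\ge j_*$. By Lemmas 6.1 and 6.2, the component of $x$ in cycle $k$ had more than $m_k^{1/2}$ sites. At least $m_k^{1/2}$ of them lie within distance $\ell_k/2$ of $x$, and these belong to $\mathfrak E_{k-j_*}$. Among them we find $n_0$ sites with mutual distances more than $10\ell_{k-j_*}$. Repeating the argument for these sites, we obtain a finite tree. The balls of radius $\ell_j$ around its leaves $(j,y)$ are disjoint.

Resonances in disjoint balls are independent, and accidents obey the product bound above. For each of the two kinds, a leaf $(j,y)$ costs at most $q_j^{2A_1+2}$, provided $A'$ is large and $\lambda$ is small. We do not need the two kinds to be independent of each other, since $\mathbb P(\Omega_1\cap\Omega_2)\le(\mathbb P(\Omega_1)\mathbb P(\Omega_2))^{1/2}$. So a given tree has probability at most $\prod2q_j^{A_1+1}$, the product being over its leaves.

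The sum $a_k$ of these products over all trees with root $(k,x)$ satisfies
$$a_k\le2q_k^{A_1+1}+\big((3\ell_k)^da_{k-j_*}\big)^{n_0},$$
where the last term is absent for $k<j_*$. We may assume $A_1\ge2^{j_*+1}(3dA+1)$. If $a_{k-j_*}\le q_{k-j_*}^{A_1}$, the last term is then at most $q_k^{2A_1}$. The claim follows by induction. $\square$

The set $T_k$ depends on $E$, but it is close to a set which does not. Let $\widehat T_k$ be the set of true candidates which carry a true mark in every thinning step up to the end of cycle $k$. Here "true" refers to the variables before any substitution. The density $\rho_k$ of $\widehat T_k$ tends to zero, and is bounded below by a fixed power of $q_k$. We claim that, for large $A_1$,
$$\mathbb P\{x\in\mathfrak E_k\cup(T_k\triangle\widehat T_k)\}\le q_0^\kappa\rho_k .\tag{8.1}$$

For $\mathfrak E_k$ this follows from Lemma 8.1. For the symmetric difference, we follow its probability, divided by the current density of marked candidates, through the construction. Initially this ratio is $O(\sigma s^d)$. A thinning step increases it by at most $2D/K=2/D$, because of marked partners, plus the contribution of substituted marks. The procedure of Section 6 removes a port only if an error lies within distance $\ell_j$ of it. By Lemma 8.1 and the bounds on accidents, the last two contributions are at most $q_j$ in cycle $j$. The total is $O(q_0^{4d\kappa})$, which proves (8.1). This fixes $A_1$, $A'$ and $k_0$.

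### Proof of Theorem 2.1

Let $\widehat H_k$ agree with $H_\omega$ outside $\widehat T_k$, and have ports with potential $\zeta_*$ on $\widehat T_k$. The number $\zeta_*$ depends on $E$, so we first remove this dependence. Divide $I$ into finitely many pieces on each of which $\zeta_*$ varies by less than $q_0^{1/4}$. We treat one piece at a time, and use one fixed value $\zeta_*$ on it, with $\Gamma_*=-\operatorname{Im}\zeta_*$. Let $\mathcal E'$ be the part of $\mathcal E_+$ in this piece.

Now $\widehat H_k$ is stationary and does not depend on $E\in\mathcal E'$. For $\operatorname{Im}z>0$ the matrix $\widehat S(z)=1+2i\Gamma_*(\widehat H_k-z)^{-1}|_{\widehat T_k}$ is an analytic contraction. Therefore
$$\varphi_k(z)=\mathbb E\big\{1-|\widehat S_{00}(z)|^2\ \big|\ 0\in\widehat T_k\big\}$$
is superharmonic, with values in $[0,1]$. We show that
$$\liminf_{\eta\searrow0}\varphi_k(E+i\eta)\ge cb\qquad\text{for all }k\text{ and all }E\in\mathcal E'.\tag{8.2}$$

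Take the configuration constructed for $E$ after cycle $k$, and replace all its potentials by $\zeta_*$. This changes $S$ by $O(q_0^{1/4}/b)$ and leaves $\|G\|$ below a deterministic bound. Since $w_x\asymp b$, we have $|S_{xx}(E+i\eta)|\le1-2c_1b$ for all ports and all small $\eta$.

Fix such an $\eta$. Restrict this operator and $\widehat H_k$ to a large cube $\Lambda$. Outside a boundary layer of volume $o(|\Lambda|)$, the diagonal entries change by $o(1)$. The two restrictions differ only on $X=\Lambda\cap\big(\mathfrak E_k\cup(T_k\triangle\widehat T_k)\big)$. By Lemma 3.3(a), their scattering matrices differ on $\widehat T_k\cap\Lambda\setminus X$ by a matrix of rank $O(|X|)$ and norm at most $2$. Its squared Hilbert–Schmidt norm is $O(|X|)$. Hence
$$\#\{x\in\widehat T_k\cap\Lambda\mid|\widehat S_{xx}|>1-c_1b\}\le C|X|/b^2+o(|\Lambda|).$$
Take expectations and use (8.1). Since $q_0^\kappa/b^2$ is small, we have $|\widehat S_{00}|\le1-c_1b$ with conditional probability at least $1/2$. This proves (8.2).

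Superharmonicity, Fatou's lemma and (8.2) give
$$\varphi_k(z)\ge\frac{cb}\pi\int_{\mathcal E'}\frac{\operatorname{Im}z}{|E-z|^2}\,dE .\tag{8.3}$$
Now let $k\to\infty$ with $z$ fixed. Given $0\in\widehat T_k$, the other sites of $\omega$ still form a percolation process with parameter $p$. Each of them belongs to $\widehat T_k$ with probability $\rho_k\to0$. So in the limit the origin is the only port. With $g_\omega(z)=G_\omega(0,0;z)$, the rank one formula gives
$$\lim_{k\to\infty}\varphi_k(z)=\mathbb E\left\{\frac{4\Gamma_*\operatorname{Im}g_\omega(z)}{|1+\zeta_*g_\omega(z)|^2}\ \middle|\ 0\in X(\omega)\right\}.$$
The integrand is a bounded continuous function of $g_\omega(z)$ on the closed upper half-plane.

Put $z=E+i\eta$ and let $\eta\searrow0$. For almost every $E\in\mathcal E'$, the right side of (8.3) tends to $cb$, and $g_\omega(E+i0)$ exists and is finite almost surely. By bounded convergence,
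$$\mathbb P\{0\in X(\omega),\ \operatorname{Im}g_\omega(E+i0)>0\}>0 .$$
The event that $G_\omega(x,x;E+i0)$ is finite and has positive imaginary part for some $x$ is translation invariant. So it has probability one. Such a site $x$ cannot lie in a finite cluster. Fubini's theorem completes the proof. $\square$

## References

[BDH25] A. Black, R. Drogin, and F. Hernández. Self-consistent equations and quantum diffusion for the Anderson model. arXiv:2506.06468.

[BO26] S. Becker and I. Oltman. Quantum percolation conjecture on regular trees. arXiv:2609.38017.

[Bor15] C. Bordenave. On quantum percolation in finite regular graphs. *Ann. Henri Poincaré*, 16:2465–2497, 2015.

[BP00] S. V. Breimesser and D. B. Pearson. Asymptotic value distribution for solutions of the Schrödinger equation. *Math. Phys. Anal. Geom.*, 3:385–403, 2000.

[BSV17] C. Bordenave, A. Sen, and B. Virág. Mean quantum percolation. *J. Eur. Math. Soc.*, 19:3679–3707, 2017.

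[BT08] B. Bercu and A. Touati. Exponential inequalities for self-normalized martingales with applications. *Ann. Appl. Probab.*, 18:1848–1869, 2008.

[CCF+86] J. T. Chayes, L. Chayes, J. R. Franz, J. P. Sethna, and S. A. Trugman. On the density of states for the quantum percolation problem. *J. Phys. A*, 19:L1173–L1177, 1986.

[dGLM59] P.-G. de Gennes, P. Lafore, and J. Millot. Sur un phénomène de propagation dans un milieu désordonné. *J. Phys. Rad.*, 20:624, 1959.

[Hör83] L. Hörmander. *The Analysis of Linear Partial Differential Operators I.* Springer, Berlin, 1983.

[KE72] S. Kirkpatrick and T. P. Eggarter. Localized states of a binary alloy. *Phys. Rev. B*, 6:3598, 1972.

[KS16] R. Kyng and S. Sachdeva. Approximate Gaussian elimination for Laplacians: fast, sparse, and simple. In *Proc. 57th IEEE FOCS*, pages 573–582, 2016.

[OAI26] OpenAI. Absolutely continuous spectrum for weak-disorder Anderson models in dimensions at least three. Preprint, github.com/openai/math, 2026.

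[SAH82] Y. Shapir, A. Aharony, and A. B. Harris. Localization and quantum percolation. *Phys. Rev. Lett.*, 49:486–489, 1982.

[Sov67] P. Soven. Coherent-potential model of substitutional disordered alloys. *Phys. Rev.*, 156:809–813, 1967.

[Tro08] J. A. Tropp. Norms of random submatrices and sparse approximation. *C. R. Math. Acad. Sci. Paris*, 346:1271–1274, 2008.

[Tro11] J. A. Tropp. Freedman's inequality for matrix martingales. *Electron. Commun. Probab.*, 16:262–270, 2011.

[Ves05] I. Veselić. Spectral analysis of percolation Hamiltonians. *Math. Ann.*, 331:841–865, 2005. arXiv:math-ph/0405006.
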